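\documentclass{amsart}
\usepackage{amssymb,amscd}
\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb CP}
\newcommand{\calP}{\mathcal P}
\newcommand{\calE}{\mathcal E}
\newcommand{\bd}{\partial}
\newcommand{\Spin}{\mathrm{Spin}}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sign}{Sign}
\DeclareMathOperator{\Hom}{Hom}

\title{A cobordism classification of embeddings of $3$--manifolds in $6$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
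We classify up to isotopy the smooth embeddings of any closed $3$--manifold $V$ in any closed $6$--manifold $W$. Beyond the homotopy class there are two invariants: a twisted second cohomology class of $V$, and a spin cobordism class which refines Moriyama's invariant $\sigma$. The classification follows from an embedding theorem valid in every codimension $\geq 3$ and for every fundamental group, which says that the lower half of the homotopy type of a complement is realized if, and only if, one cobordism class vanishes. For oriented $3$--manifolds in $S^6$ with any number of components, we obtain a closed formula in terms of cubic polynomials. We also prove a completeness theorem for $\sigma$, and we show that no algorithm decides whether a link of $3$--spheres in $S^6$ bounds given simply connected $4$--manifolds in $D^7$.
\end{abstract}

\maketitle

\section{Introduction and main results}

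Haefliger \cite{H1,H3} discovered that the smooth knots $S^3\to S^6$ form an infinite cyclic group, and he classified the links of $3$--spheres in $S^6$ \cite{H2}. In codimension at least $3$, the pair $(3,6)$ is the first pair of dimensions outside the metastable range, where the isotopy problem is governed by double points \cite{Dax}. For the existence problem the first such pair is $(4,7)$. Haefliger's classification was extended to homology spheres by Takase \cite{Ta}, to connected orientable $3$--manifolds by Skopenkov \cite{Sk}, and to orientable $3$--manifolds with two components by Avvakumov \cite{Av}. In all these works the ambient manifold is $S^6$. For a general oriented pair $W^6\supset V^3$, Moriyama \cite{Mo} used cobordism to define a rational invariant $\sigma(W,V,e)$, where $e$ is a suitable class in $H^2(W\setminus V;\Q)$.

In this paper, we show that cobordism of such triples leads to a complete invariant, provided that the cobordisms carry spin structures and maps to $W$, and that $e$ has the right twisted integral coefficients. There is no restriction on orientability, on fundamental groups, on the number of components of $V$, or on its homology class. The proof works in all higher dimensions and codimensions, so we state the two basic theorems in that generality.

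Two general theories already apply in codimension $\geq3$. The Browder--Casson--Sullivan--Wall theorem \cite{Br}, \cite[Chapter 11]{W3} takes as its input the whole homotopy type of the complement. The calculus of embeddings \cite{GW,GK} leads, in dimensions $(3,6)$, to a tower of lifting problems over configuration spaces of up to three points. Our theorem takes as its input only the lower half of the complement. In dimensions $(3,6)$ and $(4,7)$ this half is determined by the homotopy class of the map, which is what makes computation possible.

The idea of replacing the upper half of a homotopy type by a cobordism class is due to Kreck \cite{Kr}. It was applied to complements of embeddings in spheres by Skopenkov \cite{Sk} and Crowley--Skopenkov \cite{CS}. Kreck's theory has a surgery obstruction, which is hard to control when the fundamental group is not trivial. Our argument meets no such obstruction, because we do not compare two complements. We move the submanifold through a cobordism of the ambient manifold, in the spirit of \cite{Le,Br}.

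\subsection{The embedding theorem}
Manifolds are smooth and compact. Fix $r\geq3$; for dimensions $(3,6)$ and $(4,7)$ we always take $r=3$. Let $Z$ be a connected $m$--manifold with $6\leq m\leq 2r+1$, and let $X$ be a manifold of dimension $n\leq m-3$.

A \emph{model} over $Z$ is a fibration $P\to Z$ whose fibers are simply connected and have $\pi_i=0$ for $i\geq r$. A \emph{marking} of an embedding $X\to Z$ is a section of $P$ over its exterior which is $r$--connected as a map to $P$. Every embedding has a marking in an essentially unique model. For example, if $r=3$, $Z$ is simply connected, and $X$ is connected, oriented, null--homologous and of codimension $3$, then $P=Z\times\CP^\infty$. A marking is then an integral class $x$ of the complement, and $2x$ plays the role of Moriyama's class $e$.

A marked embedding with normal bundle $\nu$ gives a commutative square
\[
\begin{CD} S(\nu) @>>> P\\ @VVV @VVV\\ D(\nu) @>>> Z.\end{CD}
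\]
A \emph{formal embedding} $\xi$ is a square of this shape in which the bottom arrow need not be injective, except over $\bd X$. It has an obstruction class $\theta(\xi)$ in a relative cobordism group $\Omega_m(Z,P)$. For closed manifolds, $\theta(\xi)=[Z]-[D(\nu)]$. Section~\ref{sec:prelim} contains the precise definitions.

\begin{mainthm}\label{thm:emb}
A formal embedding $\xi$ is homotopic to that of a marked embedding if, and only if, $\theta(\xi)=0$. Consequently, a map $X\to Z$ which embeds $\bd X$ in $\bd Z$ is homotopic rel $\bd X$ to an embedding if, and only if, it underlies a formal embedding with $\theta=0$.
\end{mainthm}

\subsection{The classification theorem}
Let $V$ and $W$ be closed, with $W$ connected, $6\leq m=\dim W\leq2r$ and $\dim V\leq m-3$. We write $\Emb(V,W)$ for the set of isotopy classes of embeddings, and $\Emb(V,W;P)$ for the set of concordance classes of embeddings marked in $P$. The group $\Aut(P)$ of homotopy classes of fiber homotopy self--equivalences of $P$ acts on the latter set. A homotopy from a formal embedding $\xi$ to itself closes up to a disk bundle over $V\times S^1$. The classes of these bundles form a subgroup $I(\xi)\subset\Omega_{m+1}(W,P)$.

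\begin{mainthm}\label{thm:class}
Let $V$ and $W$ be as above.
\begin{enumerate}
\item The homotopy class of a formal embedding $\xi$ comes from $\Emb(V,W;P)$ if, and only if, $\theta(\xi)=0$ in $\Omega_m(W,P)$.
\item In that case, $\Omega_{m+1}(W,P)/I(\xi)$ acts freely and transitively on the set of its preimages in $\Emb(V,W;P)$.
\item Forgetting the marking gives a bijection
\[
\coprod_P\Emb(V,W;P)/\Aut(P)\longrightarrow\Emb(V,W),
\]
where $P$ runs over the fiber homotopy types of models.
\end{enumerate}
\end{mainthm}

In dimensions $(3,6)$ these terms have a homological description, which we state for oriented manifolds. For a free abelian group $A$, let $\calP(A)$ be the group of polynomials in $(A\oplus\Sym^3A)\otimes\Q$ that take integer values on $\Hom(A,\Z)$. Thus $\calP_k=\calP(\Z^k)$ consists of the odd integer--valued polynomials of degree $\leq3$ in $t_1,\dots,t_k$.

\begin{proposition}\label{prop:36}
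Let $f\colon V^3\to W^6$ be a map of closed oriented manifolds. Put $\pi=\pi_1W$ and $A=\bigoplus_j\Z[\pi/f_*\pi_1V_j]$, where the $V_j$ are the components of $V$.
\begin{enumerate}
\item All embeddings homotopic to $f$ have markings in one model $P$. It is the $K(A,2)$--fibration whose characteristic class in $H^3(W;A)$ is Poincar\'e dual to $V$.
\item The formal embeddings over $f$ which induce the identity of $A$, if there are any, are parametrized by $H^2(V;f^*A)$.
\item The group $\Omega_7(W,P)$ has a filtration whose quotients are subquotients of
\[
H_4(W;A),\qquad H_2(W;\Sym^2A),\qquad H_0(W;\calP(A)).
\]
The same holds for $\Omega_6(W,P)$ with $H_3(W;A)$ and $H_1(W;\Sym^2A)$.
\end{enumerate}
\end{proposition}

For general $W$, the answer still involves the homotopy classes and self--homotopies of maps $V\to W$, just as it does in the metastable range. In the next subsection we evaluate it completely in several cases.

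\subsection{Explicit classifications}\label{sec:S6intro}
For a closed spin $6$--manifold $M$ with classes $x_1,\dots,x_k\in H^2(M)$, put
\begin{equation}\label{eq:Phi}
\Phi_M=\int_M\Bigl(\frac{x^3}{6}-\frac{p_1(M)\,x}{24}\Bigr)\in\calP_k,\qquad x=t_1x_1+\dots+t_kx_k.
\end{equation}
Let $V=V_1\amalg\dots\amalg V_k$ be a closed oriented $3$--manifold with $k$ components, and fix a spin structure on it. Given an embedding $f\colon V\to S^6$, choose a normal framing compatible with the spin structures. Let $x_i$ be the second cohomology class of the exterior $C_f$ given by the linking number with $f(V_i)$. Let $w_{ij}\in H^2(V_j)$ be its restriction to the push--off of $V_j$, and put $w(f)=(w_{ij})\in H^2(V)^k$.

If $w(f)=w(f_0)$, the classes $x_i$ extend over the manifold $M=C_f\cup(-C_{f_0})$ glued by the framings, and we set $\Phi(f_0,f)=\Phi_M$. Let $I(w)\subset\calP_k$ be the subgroup generated by
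\[
\frac{t_j^3-t_j}{6}\qquad\text{and}\qquad t_it_j\sum_{l=1}^k\langle a\,w_{lj},[V_j]\rangle\,t_l
\qquad\bigl(1\leq i,j\leq k,\ a\in H^1(V_j)\bigr).
\]

\begin{mainthm}\label{thm:S6}
The map $w\colon\Emb(V,S^6)\to H^2(V)^k$ is surjective. For every embedding $f_0$, the map $f\mapsto\Phi(f_0,f)$ is a well--defined bijection from the fiber of $w$ containing $f_0$ onto $\calP_k/I(w(f_0))$.
\end{mainthm}

For $k=1$ the quotient is $\Z/d$, where $d$ is the divisibility of $w$ modulo torsion, and this is Skopenkov's theorem. The case $k=2$ is the one treated by Avvakumov.

Next come a non--orientable case and a non--simply connected case. For a group $\pi$, the elements of $\calP(\Z\pi)$ are polynomials in variables $t_g$, $g\in\pi$. Let $G_\pi$ be the group of coinvariants of $\calP(\Z\pi)$ under left translation, divided by $(t_1^3-t_1)/6$.

\begin{maincor}\label{cor:more}
\textup{(1)} If $V$ is a closed connected non--orientable $3$--manifold, then $\Emb(V,S^6)$ is in bijection with $H^2(V;\Z/2)$.

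\textup{(2)} If $W$ is a closed oriented aspherical $6$--manifold with fundamental group $\pi$, then $\Emb(S^3,W)$ is in bijection with the set of orbits of $\pi$ acting on $G_\pi$ by right translation.
\end{maincor}

\subsection{Moriyama's invariant}
Moriyama regards $\sigma$ as a function $\sigma_{W,V}\colon\calE_{W,V}\to\Q$ on the affine space of admissible classes $e$. In the situation of the next theorem, a homotopy $h$ from $f_0$ to $f_1$ determines a class $w(h)\in H^2(V)$ and an affine isomorphism $h_*\colon\calE_{W,f_0(V)}\to\calE_{W,f_1(V)}$; see Section~\ref{sec:sigma}.

\begin{mainthm}\label{thm:sigma}
Let $W$ be a closed oriented simply connected $6$--manifold with torsion--free homology, and let $V$ be an oriented rational homology $3$--sphere. Two null--homologous embeddings $f_0,f_1\colon V\to W$ are isotopic if, and only if, some homotopy $h$ between them satisfies
\[
w(h)=0\qquad\text{and}\qquad\sigma_{W,f_1(V)}\circ h_*=\sigma_{W,f_0(V)}.
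\]
\end{mainthm}

For an integral homology sphere the first condition is empty, so $\sigma$ is the only obstruction.

\subsection{$4$--manifolds in $D^7$}
Let $L$ be a link of $k$ oriented $3$--spheres in $S^6$. Surgery on $L$, with any framing, gives a manifold $M_L=C_L\cup\coprod^k(D^4\times S^2)$. We orient it by the product orientations of the pieces $D^4\times S^2$, where $x_j$ takes the value $1$ on the $j$--th copy of $S^2$. Let $\Phi_L\in\calP_k/I(0)$ be the class of $\Phi_{M_L}$. By Theorem~\ref{thm:S6}, applied with $f_0$ the unlink, $L\mapsto\Phi_L$ is a bijection on isotopy classes.

Let $X_1,\dots,X_k$ be closed connected oriented $4$--manifolds, and let $X_j^\circ$ be $X_j$ minus an open ball. We identify $H^4(X_j)$ with $\Z$.

\begin{mainthm}\label{thm:D7}
The link $L$ extends to an embedding $X_1^\circ\amalg\dots\amalg X_k^\circ\to D^7$ if, and only if, there are classes $c_j,\gamma_{ij}\in H^2(X_j)$ $(i\neq j)$ with $c_j\equiv w_2(X_j)\bmod 2$ such that
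\[
\Phi_L+\sum_{j=1}^k\Bigl(\frac{c_j^2-\Sign X_j}{8}\,t_j+\frac{t_j\,\gamma_j(\gamma_j+t_jc_j)}{2}\Bigr)=0
\]
in $\calP_k/I(0)$, where $\gamma_j=\sum_{i\neq j}t_i\gamma_{ij}$.
\end{mainthm}

For the unknot this is the criterion $c^2=\Sign X$ of Bo\'echat and Haefliger \cite{BH}. With many components, the equations are as hard as arbitrary Diophantine equations.

\begin{mainthm}\label{thm:undec}
There is no algorithm which, given integers $g_1,\dots,g_k\geq0$ and a link $L$ specified by $\Phi_L$, decides whether $L$ extends to an embedding of $\coprod_j(\#^{g_j}S^2\times S^2)^\circ$ in $D^7$.
\end{mainthm}

So the embedding problem is undecidable, even for simply connected manifolds, in the very first pair of dimensions of codimension $\geq3$ outside the metastable range. Hilbert's tenth problem was used in a similar way for the extension of maps by \v{C}adek et al.\ \cite{CKMVW}, and for embeddings in much higher dimensions by Manin and Weinberger \cite{MW}.

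\medskip
The paper is organized as follows. Section~\ref{sec:prelim} sets up formal embeddings. Section~\ref{sec:bordism} computes the cobordism groups needed when $r=3$. Theorems~\ref{thm:emb} and~\ref{thm:class} are proved in Sections~\ref{sec:proof1} and~\ref{sec:proof2}, which do not depend on Section~\ref{sec:bordism}. Section~\ref{sec:explicit} proves Theorem~\ref{thm:S6} and Corollary~\ref{cor:more}, Section~\ref{sec:sigma} proves Theorem~\ref{thm:sigma}, and Section~\ref{sec:D7} proves Theorems~\ref{thm:D7} and~\ref{thm:undec}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
The disk and sphere bundles of a Euclidean vector bundle $\nu$ are $D(\nu)$ and $S(\nu)$. Embeddings are proper and come with tubular neighborhoods. The \emph{exterior} $C_f$ of $f$ is the closure of the complement of the tubular neighborhood. Spaces have the homotopy types of CW--complexes. A map is $j$--\emph{connected} if it is bijective on $\pi_i$ for $i<j$ and surjective on $\pi_j$. Relative groups of a map $P\to Z$ are written as those of a pair $(Z,P)$. We put $\pi=\pi_1Z$ and identify $\pi$--modules with local systems on $Z$. Coefficients are $\Z$ unless they are shown, and $I=[0,1]$.

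\subsection{Cobordism groups}
Let $B_r$ be the $r$--connected cover of $BO$, so that $B_3=B\Spin$. A \emph{structured map} from a manifold $N$ is a map $g\colon N\to Z$ together with a lift to $B_r$ of the stable bundle $TN-g^*TZ$. The identity of $Z$ and the projection $Z\times I\to Z$ have canonical structures. A \emph{cycle} in $(Z,P)$ is a structured map $g\colon N\to Z$ with a lift of $g|_{\bd N}$ to $P$. The cobordism group $\Omega_j(Z,P)$ of $j$--dimensional cycles lies in the usual exact sequence
\[
\dots\to\Omega_j(P)\to\Omega_j(Z)\to\Omega_j(Z,P)\xrightarrow{\bd}\Omega_{j-1}(P)\to\cdots.
\]
If $P\to Z$ has a section, then $\bd$ is injective. We use two standard rules.
\begin{enumerate}
\item[(C1)] Removing a codimension $0$ submanifold over which the lift extends does not change the class of a cycle, or the class rel ends of a cobordism of cycles.
\item[(C2)] For two cobordisms $N,N'$ between the same cycles, put $d(N,N')=[N\cup(-N')]$. This class vanishes if $N$ and $N'$ are cobordant rel ends. It satisfies $d(N,N')+d(N',N'')=d(N,N'')$, and it is additive under composition of cobordisms.
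\end{enumerate}

\subsection{Formal embeddings}
\begin{definition}\label{def:formal}
A \emph{formal embedding} $\xi=(\nu,g,\ell)$ of $X$ in $(Z,P)$ consists of the following data.
\begin{enumerate}
\item A vector bundle $\nu$ of rank $m-n$ over $X$, and a structured map $g\colon D(\nu)\to Z$ which restricts over $\bd X$ to an embedding into $\bd Z$ with its canonical structure. We write $C_\bd\subset\bd Z$ for the exterior of this embedding.
\item A lift $\ell$ to $P$ of the map $S(\nu)\cup C_\bd\to Z$.
\end{enumerate}
We require that
\begin{equation}\label{eq:conn}
Q=D(\nu)\cup_{S(\nu)}P\longrightarrow Z\quad\text{is $(r+1)$--connected.}
\end{equation}
The \emph{underlying map} is $g|_X$. A \emph{homotopy} consists of such data over $X\times I$, constant over $\bd X$ and $C_\bd$.
\end{definition}

Glue $Z$ and $-D(\nu)$ along $D(\nu|_{\bd X})$, as in the proof of \cite[Proposition 4.1]{Mo}. The boundary of the result is $C_\bd\cup S(\nu)$, where $\ell$ is defined. We obtain a homotopy invariant
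\[
\theta(\xi)=[Z\cup(-D(\nu))]\in\Omega_m(Z,P).
\]

\begin{lemma}\label{lem:mark}
Let $f\colon X\to Z$ be an embedding.
\begin{enumerate}
\item A section $\ell\colon C_f\to P$ is a marking if, and only if, its restriction satisfies \eqref{eq:conn}.
\item The embedding has a marking in some model. For any two markings $\ell$ in $P$ and $\ell'$ in $P'$, there is a fiber homotopy equivalence $\phi\colon P\to P'$ with $\phi\ell\simeq\ell'$ through sections.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Here $Q=Z\cup_{C_f}P$, and $Q\to Z$ is a retraction. It is $(r+1)$--connected exactly when $Z\to Q$ is $r$--connected. The spaces $C_f$, $P$ and $Q$ have fundamental group $\pi$, and $H_*(Q,Z;\Z\pi)=H_*(P,C_f;\Z\pi)$. The claim follows from the Hurewicz theorem.

(2) The inclusion $C_f\to Z$ is $2$--connected, so its Moore--Postnikov factorization provides a model and a marking. The obstructions to constructing $\phi$ lie in $H^{i+1}(P,C_f;\pi_i(P'_z))$, and these groups vanish both for $i<r$ and for $i\geq r$. On fibers, $\phi$ is a compatible map between two Postnikov sections of the homotopy fiber of $C_f\to Z$, so it is an equivalence.
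\end{proof}

\subsection{Dimensions $(3,6)$ and $(4,7)$}\label{sec:codim3}
Let $r=3$ and $m-n=3$. A model has fibers $K(A,2)$ for a $\pi$--module $A=\pi_3(Z,P)$. It is determined by $A$ and its characteristic class $\kappa\in H^3(Z;A)$, the obstruction to a section. The group $\Aut(P)$ is an extension of the stabilizer of $\kappa$ in $\Aut_\pi(A)$ by $H^2(Z;A)$.

For a map $f\colon(X,\bd X)\to(Z,\bd Z)$, let $\tilde X$ be the pull--back of the universal cover of $Z$, and let $\mathcal O$ be the orientation system of $f^*TZ-TX$. Put
\[
A_f=H_0(\tilde X;\mathcal O).
\]
This $\pi$--module has one summand, $\Z$ or $\Z/2$, for each component of $\tilde X$. The Gysin map $f_!$ sends the tautological class in $H^0(X;\mathcal O\otimes f^*A_f)$ to a class $\kappa_f\in H^3(Z;A_f)$. Let $P_f$ be the model given by $(A_f,\kappa_f)$. It depends only on the homotopy class of $f$. For data $(\nu,g,\ell)$ over $f$, the Thom isomorphism gives the \emph{meridian map}
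\[
A_f\cong H_3(D(\nu),S(\nu);\Z\pi)\longrightarrow H_3(Z,P;\Z\pi)=A.
\]

\begin{lemma}\label{lem:three}
\textup{(1)} Condition \eqref{eq:conn} holds if, and only if, the meridian map is an isomorphism.

\textup{(2)} An embedding $f$ has a marking in $P_f$.

\textup{(3)} Fix the underlying map $f$, the meridian isomorphism, and compatible boundary data. Up to homotopy, the formal embeddings are the sections rel $\bd X$ of a fibration over $X$ whose fiber is simply connected, with $\pi_2=A$, $\pi_3=0$ and $\pi_4=\Z$. In particular, the only obstruction to their existence lies in $H^3(X,\bd X;f^*A)$.
\end{lemma}
\begin{proof}
(1) The pairs $(Q,P)$ and $(Z,P)$ are $2$--connected, the map $\pi_3(Q,P)\to\pi_3(Z,P)$ is the meridian map, and $\pi_4(Z,P)=0$. Now use the exact sequence of the triple.

(2) A marking is a section over $C_f$. The obstruction to extending it over the normal disks is the Thom class with its tautological coefficients. So the model has characteristic class $\kappa_f$.

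(3) Contract the fibers of $D(\nu)$ in $Z$. Over a point $x\in X$, we must then choose a Euclidean $3$--space $E$, a spin structure on $T_xX\oplus E-T_{f(x)}Z$, and a map $S(E)\to K(A,2)$ in a given homotopy class. The first two choices form the $3$--connected space $B\Spin(3)$, which has $\pi_4=\Z$. The last choice forms a $K(A,2)$.
\end{proof}

When $X$ has dimension $4$, we call the change of a section over a small ball by a generator of $\pi_4=\Z$ a \emph{twist}. A twist replaces $S(\nu)$ by its fiber sum with the $S^2$--bundle $\pm\CP^3\to S^4$. Here $\CP^3$ is mapped to a fiber of $P$ so that a line goes to a meridian.

\section{Spin cobordism groups of $K(A,2)$}\label{sec:bordism}

In this section $r=3$. In the Atiyah--Hirzebruch spectral sequence for spin cobordism, the differentials $d_2$ leaving the rows $1$ and $0$ are the dual of $Sq^2$ and its composite with reduction mod $2$, respectively \cite{Te}. The coefficient groups in degrees $0,\dots,6$ are $\Z,\Z/2,\Z/2,0,\Z,0,0$.

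\subsection{Free coefficients}
\begin{lemma}\label{lem:free}
If $A$ is free abelian, the groups $\tilde\Omega^{\Spin}_q(K(A,2))$ for $q=0,\dots,6$ are
\[
0,\quad0,\quad A,\quad0,\quad\Sym^2A,\quad0,\quad\calP(A).
\]
The last isomorphism is given by \eqref{eq:Phi}.
\end{lemma}
\begin{proof}
By passing to a direct limit, we may assume that $K=K(A,2)=(\CP^\infty)^k$. With mod $2$ coefficients, $Sq^2$ is injective on $H^2(K)$, and its image is the kernel of $Sq^2$ on $H^4(K)$. Hence the groups vanish for $q=3,5$. For $q=4$ we obtain the kernel of $H_4(K)\to H_2(K;\Z/2)$, which the quadratic form $\int x^2/2$ identifies with $\Sym^2A$.

For $q=6$ we use Wall's theorem \cite{W1}. It says that closed simply connected spin $6$--manifolds with torsion--free homology are classified by $b_3$, the trilinear form $\mu$ and the linear form $p_1$ on $H^2$, and that the pairs $(\mu,p_1)$ which occur are those with
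\[
\mu(x,x,y)\equiv\mu(x,y,y)\bmod2,\qquad p_1(x)\equiv4\mu(x,x,x)\bmod24.
\]
Formula \eqref{eq:Phi} identifies these pairs with $\calP_k$; the form $\mu$ is the third difference of $\Phi_M$. By surgery, every cobordism class is represented by such a manifold $M$ with $H_2(M)=A$. So $\Phi$ maps the cobordism group onto $\calP_k$. If $\Phi_M=0$,  then $M$ is a connected sum of copies of $S^2\times S^4$ and $S^3\times S^3$, and it bounds over $K$.
\end{proof}

For oriented $Z$, the filtration by skeleta gives a spectral sequence
\begin{equation}\label{eq:ss}
E^2_{p,q}=H_p\bigl(Z;\tilde\Omega_q^{\Spin}(K(A,2))\bigr)\ \Longrightarrow\ \Omega_{p+q+1}(Z,P).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:36}]
The module $A$ is $A_f$, so (1) is Lemma~\ref{lem:three}\,(2). Part (2) follows from Lemma~\ref{lem:three}\,(3) by obstruction theory, since $\dim V=3$. Part (3) follows from \eqref{eq:ss} and Lemma~\ref{lem:free}.
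\end{proof}

\subsection{Sphere bundles}
Let $\nu$ be an oriented bundle of rank $3$ over a closed connected oriented $4$--manifold $N$, with $w_2(\nu)=w_2(N)$. Suppose that $y\in H^2(S(\nu))$ has degree $1$ on the fibers. By the Gysin sequence, the Euler class of $\nu$ vanishes, so $S(\nu)$ is the projective bundle of a complex bundle $E$ of rank $2$. After tensoring $E$ with a line bundle, $y$ is the hyperplane class, and
\[
y^2=cy+b,\qquad c=-c_1(E),\quad b=-c_2(E).
\]
The pairs $(c,b)$ which occur are exactly those with $c\equiv w_2(N)\bmod 2$.

\begin{lemma}\label{lem:bundle}
For $x=ty+\gamma$ with $\gamma\in H^2(N)$, we have
\[
\int_{S(\nu)}\Bigl(\frac{x^3}6-\frac{p_1x}{24}\Bigr)
=(c^2+b)\,\frac{t^3-t}6+\frac{c^2-\Sign N}8\,t+\frac{t\gamma(\gamma+tc)}2 .
\]
If $\Sign N=0$ and $c=2\gamma'$, this differs from $\frac12t(\gamma+t\gamma')^2$ by an integer multiple of $(t^3-t)/6$.
\end{lemma}
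\begin{proof}
Integration over the fiber sends $y,y^2,y^3$ to $1,c,c^2+b$. Therefore
\[
\int x^3=t^3(c^2+b)+3t^2c\gamma+3t\gamma^2.
\]
The vertical tangent bundle has Euler class $2y-c$, whose square is $c^2+4b$. So $\int p_1x=t(3\Sign N+c^2+4b)$, and the formula follows. For the last assertion, note that $c^2/8$ is an integer, since $N$ is then spin.
\end{proof}

In particular, a twist on the $j$--th component changes $\Phi$ by $\pm(t_j^3-t_j)/6$.

\subsection{Coefficients $\Z/2$}
\begin{lemma}\label{lem:Z2}
For $K=K(\Z/2,2)$, we have $\tilde\Omega_5^{\Spin}(K)=0$, and $\tilde\Omega_6^{\Spin}(K)$ is generated by $\CP^3$.
\end{lemma}
\begin{proof}
In degrees $\leq7$, the ring $H^*(K;\Z/2)$ is polynomial on $x$, $y=Sq^1x$ and $z=Sq^2y$. The integral groups $H_5$, $H_6$ and $H_7$ have order $2$. The first is detected by $z$ and the second by $x^3$. The third is detected by $xz$, and it is annihilated by $x^2y=Sq^1x^3$. We have
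\[
Sq^2x=x^2,\qquad Sq^2y=z,\qquad Sq^2x^2=y^2,\qquad Sq^2(xy)=x^2y+xz.
\]
It follows that $E^3$ vanishes in the positions $(5,0)$, $(4,1)$, $(3,2)$, $(5,1)$ and $(4,2)$. This proves the first claim, and leaves the positions $(6,0)$ and $(2,4)$ in degree $6$. The first of them is generated by $\CP^3$.

The second is generated by $K3\times S^2$. In $\Omega_6^{\Spin}(\CP^\infty)=\calP_1$ this manifold represents $2t$, which is divisible by $2$. Complex conjugation of $\CP^\infty$ acts by $-1$ on $\calP_1$ and does not change the map to $K$. So $2\calP_1$ maps to zero.
\end{proof}

\section{Proof of Theorem~\ref{thm:emb}}\label{sec:proof1}

\subsection{Surgery, handles and disjunction}
We use three known results.
\begin{enumerate}
\item[(S)] \cite[Corollary 1]{Kr} Let $B\to BO$ be a fibration with $B$ connected and of finite type. A normal $B$--structure $Y\to B$ on a compact manifold can be made $\lfloor\dim Y/2\rfloor$--connected by surgeries in the interior.
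\item[(H)] \cite[Theorem 3]{W2} Let $Z$ be one end of a cobordism $Y$. If $(Y,Z)$ is $s$--connected and $s\leq\dim Y-4$, then $Y$ has a handle decomposition on $Z$ with no handles of index $\leq s$.
\item[(D)] \cite{GK}; see also \cite{KW}. Let $X^n\subset N^m$ be a proper submanifold and $\Sigma^p$ a closed manifold, with $n,p\leq m-3$. The square formed by the spaces of embeddings and the spaces of maps of $\Sigma$ into $N\setminus X$ and into $N$ is $(2m-2p-n-3)$--cartesian.
\end{enumerate}
When $2p\leq m$, the number in (D) is non--negative. So a homotopy from an embedding $\Sigma\to N$ to a map which misses $X$ can be deformed to an isotopy, keeping the initial map fixed and the final map away from $X$. Only this consequence is used. In dimensions $(3,6)$ and $(4,7)$ it can be replaced by the Whitney trick (Remark~\ref{rem:whitney}).

\subsection{Moving a submanifold through a cobordism}
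The next proposition is the main step.

\begin{proposition}\label{prop:key}
Let $Y$ be a cobordism from an $m$--manifold $Z'$ to $Z$, which is the product $\bd Z\times I$ on the boundary. Let $G\colon Y\to Z$ be a structured map which is the identity on $Z$ and the projection on $\bd Z\times I$. Let $X\subset Z'$ be a submanifold, and let $\ell$ be a lift of $G$ to $P$ over its exterior. Assume that $G$ and $\ell$ restrict to a formal embedding of $X$.

Then, after surgeries in the interior of $Y$, there is an embedding $X\times I\subset Y$ which runs from $X\subset Z'$ to a submanifold of $Z$, and $\ell$ extends over its exterior. The embedding and the lift are products over $\bd Z\times I$.
\end{proposition}
\begin{proof}
\emph{Step 1: the handle decomposition.} Put $s=\lfloor(m+1)/2\rfloor$, so that $3\leq s\leq r+1$. The structured map $G$ is a normal structure $Y\to Z\times B_r$. By (S) we can make it $s$--connected. Then $G$ is $s$--connected, because $B_r$ is $r$--connected. The inclusion of $Z$ is a right inverse of $G$, so $(Y,Z)$ is $(s-1)$--connected.

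By (H), $Y$ is built on $Z$ from handles of index $\geq s$. Dually, it is built on $Z'$ from handles of index
\[
j\leq m+1-s=\lfloor m/2\rfloor+1.
\]
We arrange them by increasing index, and extend the submanifold and the lift across one handle at a time.

Let $N$ be the level that has been reached, with $X\subset N$, exterior $C$, and lift $\ell\colon C\to P$. Let $D^j$ be the core of the next handle, and $\Sigma=\bd D^j\subset N$. An isotopy of $\Sigma$ in $N$ does not change $Y$; it changes the handle decomposition and adds its trace to the core. It suffices to achieve the following by such an isotopy:
\begin{equation}\label{eq:goal}
\Sigma\subset\operatorname{Int}C,\quad\text{and $\ell|_\Sigma$ extends to a lift of $G|_{D^j}$.}
\end{equation}
Indeed, $X$ then passes through the elementary cobordism as a product. Its exterior there is $C\times I$ with the handle attached, so the lift extends by the homotopy lifting property. Condition \eqref{eq:conn} persists at the next level, since it is invariant under homotopy.

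For $j\leq2$, we obtain \eqref{eq:goal} from general position and the simple connectivity of the fibers of $P$. Assume from now on that $j\geq3$.

\emph{Step 2: the map $C\to N\times_ZP$ is $(j-1)$--connected.} The manifold $Y$ is obtained from $N\times I$ by attaching handles of index $\geq j$ on one side, and handles of index $\geq m+1-j$ on the other. We have $m+1-j\geq\max(3,j-1)$. Hence $N\to Y$, and so also $N\to Z$, is both $2$--connected and $(j-2)$--connected. In particular $C$, $N$ and $P$ are connected and have fundamental group $\pi$.

Consider $Q=N\cup_CP=D(\nu)\cup_{S(\nu)}P$. By \eqref{eq:conn}, the map $N\to Q$ is $(j-2)$--connected. Since
\[
H_*(P,C;\Z\pi)=H_*(Q,N;\Z\pi),
\]
the map $C\to P$ is $(j-2)$--connected too. The inclusion $C\to N$ is $2$--connected, because the codimension is at least $3$. By the Blakers--Massey theorem, the map from $C$ to the homotopy pull--back of $N\to Q\leftarrow P$ is $(j-1)$--connected. By \eqref{eq:conn} again, the map from that pull--back to $N\times_ZP$ is $r$--connected. Since $j-1\leq r$, the claim follows.

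\emph{Step 3: the isotopy.} Choose any lift of $G|_{D^j}$ to $P$, and let $\lambda$ be its restriction to $\Sigma$. Together with the inclusion, $\lambda$ defines a map $\Sigma\to N\times_ZP$. As $\dim\Sigma=j-1$, this map factors through $C$ up to homotopy, by Step 2. Thus there is a homotopy $\iota_u\colon\Sigma\to N$ from the inclusion to a map into $C$, and there are lifts $\lambda_u$ of $G\iota_u$ with
\[
\lambda_0=\lambda,\qquad\lambda_1=\ell\iota_1.
\]
Since $2(j-1)\leq m$ and $m\geq6$, we can use (D) to deform $\iota_u$ to an isotopy, keeping $\iota_0$ fixed and $\iota_1$ in $C$. The lifts $\lambda_u$ can be carried along with the same end conditions, because $P\to Z$ is a fibration. They extend the chosen lift on $D^j$ over the trace of the isotopy, and agree with $\ell$ on the new attaching sphere. This proves \eqref{eq:goal}.
\end{proof}

\begin{remark}\label{rem:whitney}
When $r=3$ and $m-n=3$, Step 3 can be done directly. Since $\pi_1N=\pi$, Lemma~\ref{lem:three}\,(1) shows that $A_f=\pi_3(N,C)\to\pi_3(Z,P)=A$ is an isomorphism.

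If $j=3$, then $\Sigma$ misses $X$ by general position, and the obstruction to \eqref{eq:goal} lies in $A$. We cancel it by tubing $\Sigma$ to meridian spheres, which is an isotopy in $N$.

If $j=4$, the equivariant intersection number of $\Sigma$ with $X$ is the image of $[\Sigma]$ in $\pi_3(N,C)$. It vanishes, because $\Sigma$ is null--homotopic in $Z$. The Whitney trick moves $\Sigma$ off $X$, and the lift extends because $\pi_3K(A,2)=0$.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:emb}}
Suppose that $\xi$ comes from a marked embedding. By (C1), we may remove the exterior from $Z\cup(-D(\nu))$. What remains is a double, so $\theta(\xi)=0$.

Conversely, suppose that $\theta(\xi)=0$. Then there is a structured map $Y\to Z$ with
\[
\bd Y=\bigl(Z\cup(-D(\nu))\bigr)\cup(-C'),\qquad\bd C'=C_\bd\cup S(\nu),
\]
and $\ell$ extends over $C'$. The manifold $Z'=D(\nu)\cup_{S(\nu)}C'$ has boundary $\bd Z$, and it contains $X$ with exterior $C'$. After introducing corners, $Y$ is a cobordism from $Z'$ to $Z$ as in Proposition~\ref{prop:key}.

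The proposition gives $X\times I\subset Y$ and a lift over its exterior. At the end $Z$, we obtain an embedding of $X$ and a section over its exterior. The tubular neighborhood of $X\times I$ is a homotopy from $\xi$ to the restriction of these data. The section is therefore a marking, by Lemma~\ref{lem:mark}\,(1).

The second sentence of the theorem follows from the first and Lemma~\ref{lem:mark}\,(2).\qed

\section{Proof of Theorem~\ref{thm:class}}\label{sec:proof2}

\subsection{The difference invariant}
A \emph{concordance} of marked embeddings is an embedding $V\times I\to W\times I$, marked in $P\times I$, which restricts to the given data at the two ends.

Let $f_0$ and $f_1$ be marked embeddings, and let $h$ be a homotopy between their formal embeddings, with bundle $\nu_h$ over $V\times I$. Together with the two markings, $h$ defines a formal embedding of $V\times I$ in $(W\times I,P\times I)$. Its obstruction is
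\[
\theta(f_0,h,f_1)=d\bigl(W\times I,D(\nu_h)\bigr)\in\Omega_{m+1}(W,P).
\]
Here $W\times I$ is regarded as a cobordism of cycles between the two tubular neighborhoods, the rest of its boundary being lifted by the markings. Up to a fixed sign,
\begin{equation}\label{eq:M}
\bd\,\theta(f_0,h,f_1)=[M]\in\Omega_m(P),\qquad M=C_{f_1}\cup S(\nu_h)\cup(-C_{f_0}).
\end{equation}

Two copies of $W\times I$ composed along the tubular neighborhood of $f_1$ differ from $W\times[0,2]$ by a copy of $C_{f_1}\times I$, which is lifted. So (C1) and (C2) give
\begin{equation}\label{eq:add}
\theta(f_0,hh',f_2)=\theta(f_0,h,f_1)+\theta(f_1,h',f_2).
\end{equation}
If $h$ is a self--homotopy of the formal embedding $\xi$ of $f_0$, then (C1) gives
\[
\theta(f_0,h,f_0)=d\bigl(D(\nu)\times I,D(\nu_h)\bigr).
\]
By definition, $I(\xi)$ is the set of the classes on the right. By (C2) it is a subgroup, and it depends only on the homotopy class of $\xi$. By \eqref{eq:add}, as $h$ varies, the classes $\theta(f_0,h,f_1)$ fill out exactly one coset
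\[
\theta(f_0,f_1)\in\Omega_{m+1}(W,P)/I(\xi).
\]

\subsection{Proof of Theorem~\ref{thm:class}}
Part (1) is Theorem~\ref{thm:emb}. In view of \eqref{eq:add}, part (2) follows from two claims.

\emph{Claim 1: $\theta(f_0,f_1)=0$ if, and only if, $f_0$ and $f_1$ are concordant.} If the coset vanishes, then $\theta(f_0,h,f_1)=0$ for some $h$. Since $m+1\leq2r+1$, Theorem~\ref{thm:emb} applies to $W\times I$ and produces a concordance. Conversely, the projection of a concordance to $W$ is a homotopy $h$ with $\theta(f_0,h,f_1)=0$.

\emph{Claim 2: for a fixed $f_0$, every coset occurs.} Let $N$ be any $(m+1)$--dimensional cycle in $(W,P)$. Put $Y=(W\times I)\amalg N$. This is a cobordism from $W\amalg(-\bd N)$ to $W$. Its initial end contains $f_0(V)$, and the exterior there is lifted to $P$.

Proposition~\ref{prop:key} gives a manifold $Y'$ cobordant to $Y$ rel boundary, together with $V\times I\subset Y'$ and a lift over its exterior. So we obtain a marked embedding $f_1$ at the other end and a homotopy $h$. By (C1), $d(Y',D(\nu_h))=0$. Therefore
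\[
\theta(f_0,h,f_1)=d(W\times I,Y')=d(W\times I,Y)=-[N].
\]

It remains to prove (3). Concordance implies isotopy in codimension $\geq3$ \cite{Hu}, so the map is well--defined. It is surjective by Lemma~\ref{lem:mark}\,(2). Suppose that two marked embeddings $f_0$ and $f_1$ are isotopic as unmarked embeddings. By the homotopy lifting property, the marking of $f_0$ extends along an ambient isotopy. This gives a concordance from $f_0$ to $f_1$ with some marking, and by Lemma~\ref{lem:mark}\,(2) that marking differs from the given one by a fiber homotopy equivalence. Hence the map is injective.\qed

\section{Explicit classifications}\label{sec:explicit}

From now on $r=3$. Over $S^6$ every model is a product, and \eqref{eq:ss} shows that $\bd$ induces isomorphisms
\begin{equation}\label{eq:S6}
\Omega_j(S^6,P)\cong\tilde\Omega^{\Spin}_{j-1}(K(A,2))\qquad(j\leq7).
\end{equation}
The space of maps from a $3$--manifold to $S^6$ is simply connected. So we may take the underlying maps of formal embeddings, and of their homotopies, to be constant.

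\subsection{Proof of Theorem~\ref{thm:S6}}
Here $A=\Z^k$ and $\Aut(P)=GL_k(\Z)$. Every embedding has exactly one marking, up to homotopy, for which the meridians are the standard basis, namely $(x_1,\dots,x_k)$. By Theorem~\ref{thm:class}\,(3), it suffices to classify the marked embeddings normalized in this way.

In a formal embedding, the spin structure of $V$ gives $\nu$ a spin structure. Hence $S(\nu)$ is the projective bundle of an $SU(2)$--bundle. Let $u$ be its hyperplane class. Over $V_j$, a normalized lift has the form
\[
x_i=\delta_{ij}u+w_{ij},\qquad w_{ij}\in H^2(V_j).
\]
For an embedding these are the classes of Section~\ref{sec:S6intro}, because $u$ vanishes on a push--off. Thus the normalized formal embeddings are the maps $V\to BSU(2)\times(\CP^\infty)^k$, and their homotopy classes correspond to the elements $w\in H^2(V)^k$.

By \eqref{eq:S6} and Lemma~\ref{lem:free}, we have $\Omega_6(S^6,P)=0$ and $\Omega_7(S^6,P)=\calP_k$. So every $w$ is realized, by Theorem~\ref{thm:class}\,(1). By \eqref{eq:M}, the difference invariant is $\pm\Phi(f_0,f)$. It remains to show that $I(\xi)=I(w)$.

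A self--homotopy gives, over each $V_j\times S^1$, an $SU(2)$--bundle with arbitrary $c_2$, and classes
\[
x_i=\delta_{ij}u+w_{ij}+a_{ij}\tau.
\]
Here $\tau$ generates $H^1(S^1)$, and the $a_{ij}\in H^1(V_j)$ are arbitrary. Apply Lemma~\ref{lem:bundle} with $y=x_j$, so that $c=2(w_{jj}+a_{jj}\tau)$. The $j$--th component contributes an integer multiple of $(t_j^3-t_j)/6$, which can be chosen freely by means of $c_2$, plus
\[
\frac{t_j}2\int_{V_j\times S^1}\Bigl(\sum_it_i(w_{ij}+a_{ij}\tau)\Bigr)^2
=t_j\sum_{i,l}t_it_l\,\langle a_{ij}w_{lj},[V_j]\rangle.
\]
The sums of these contributions are exactly the elements of $I(w)$.\qed

\subsection{Proof of Corollary~\ref{cor:more}}
(1) Here $A=\Z/2$ and $\Aut(P)$ is trivial. Formal embeddings exist by Whitney's embedding theorem, and by Lemma~\ref{lem:three}\,(3) their homotopy classes are parametrized by $H^2(V;\Z/2)$. By \eqref{eq:S6} and Lemma~\ref{lem:Z2}, $\Omega_6(S^6,P)=0$, and $\Omega_7(S^6,P)$ is generated by $\CP^3$. This generator lies in $I(\xi)$, as it is obtained by twisting the constant homotopy. By Theorem~\ref{thm:class}, each formal class contains exactly one isotopy class.

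(2) Every map $S^3\to W$ is null--homotopic, so $A=\Z\pi$ and there is just one model. The group $\pi$ is torsion--free, so it acts freely on the unordered pairs of its elements. Thus $A$ and $\Sym^2A$ are free modules, and \eqref{eq:ss} gives $\Omega_7(W,P)=H_0(\pi;\calP(A))$. Also $H^2(W;A)\cong H_4(\tilde W)=0$, so $\Aut(P)=\Aut_\pi(A)$.

By Lemma~\ref{lem:three}, the homotopy class of a formal embedding is determined by the $\pi$--orbit of its meridian, which is a free generator of $A$. So $\Aut(P)$ permutes these classes transitively. Let $f_0$ be an unknot in a small ball, marked so that its meridian is $1\in\Z\pi$, and let $\xi$ be its formal embedding. The stabilizer of the class of $\xi$ is $\pi$, acting on $A$ by right translation.

A self--homotopy of $\xi$ preserves the meridian, so its underlying map $S^3\times S^1\to W$ is trivial on $\pi_1$, and hence null--homotopic. As $H^2(S^3\times S^1)=0$, Lemma~\ref{lem:bundle} shows that $I(\xi)$ is generated by $(t_1^3-t_1)/6$. Thus $\theta(f_0,\cdot)$ identifies the preimages of $[\xi]$ with $G_\pi$.

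Finally, the stabilizer $\pi$ fixes the concordance class of $f_0$, because moving the ball around a loop translates the meridian. Since $\theta$ is natural, the stabilizer acts on $G_\pi$ by right translation. Now apply Theorem~\ref{thm:class}\,(3).\qed

\section{Moriyama's invariant}\label{sec:sigma}

\subsection{Review of $\sigma$}
Let $W^6\supset V^3$ be closed and oriented. The set $\calE_{W,V}$ consists of the classes $e\in H^2(W\setminus V;\Q)$ which restrict on the normal sphere bundle to the Euler class of its vertical tangent bundle. The invariant $\sigma$ is additive, and it equals $\Sign X$ on the boundary of a $7$--dimensional triple $(Z,X,e)$ of the same kind \cite[Theorem 2]{Mo}. By \cite[Lemma 3.2 and Proposition 3.4]{Mo}, it follows that
\[
\sigma(M,\emptyset,e)=\frac16\int_M\bigl(p_1(M)\,e-e^3\bigr).
\]
Let $M$ be as in \eqref{eq:M}, and let $e\in H^2(M;\Q)$ restrict to classes $e_i\in\calE_{W,f_i(V)}$. The cobordism in the proof of \cite[Proposition 4.1]{Mo}, taken with $X=V\times I$, gives
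\begin{equation}\label{eq:sigma}
\sigma_{W,f_1(V)}(e_1)-\sigma_{W,f_0(V)}(e_0)=\frac16\int_M\bigl(p_1(M)\,e-e^3\bigr).
\end{equation}

\subsection{The invariants of a homotopy}
Assume the hypotheses of Theorem~\ref{thm:sigma}, so that $P=W\times\CP^\infty$. We mark an embedding $f$ by a class $x\in H^2(C_f)$ with value $1$ on the meridian. Such a class is Poincar\'e dual to a $4$--chain bounded by $f(V)$, and it is unique up to $H^2(W)$. Since $H^2(V;\Q)=0$, we have
\[
\calE_{W,f(V)}=2x+H^2(W;\Q).
\]
Let $h$ be a homotopy of maps from $f_0$ to $f_1$. Choose a marking $x_0$ of $f_0$. Adding the track of $h$ to the dual chain gives a marking $x_1$ of $f_1$. We define
\[
h_*(2x_0+a)=2x_1+a\qquad(a\in H^2(W;\Q)).
\]
We define $w(h)\in H^3(V\times I,V\times\bd I)=H^2(V)$ to be the obstruction of Lemma~\ref{lem:three}\,(3) to covering $h$ by a homotopy of formal embeddings. Neither $h_*$ nor $w(h)$ depends on $x_0$, because another choice changes both markings by the same automorphism of $P$.

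\subsection{Proof of Theorem~\ref{thm:sigma}}
An isotopy clearly satisfies both conditions. Conversely, suppose that $h$ satisfies them. Since $w(h)=0$, we can cover $h$ by a homotopy of formal embeddings. Let $M$ be the manifold \eqref{eq:M}, with its class $x$ and its map to $W$.

The spectral sequence \eqref{eq:ss} degenerates rationally, because $P$ is a product, and its terms with $q\leq6$ are torsion--free. So $\Omega_7(W,P)$ is torsion--free. It injects into $\Omega_6(P)$, and $M$ bounds over $W$. Hence $\theta(f_0,h,f_1)$ vanishes as soon as the numbers
\[
\int_Mx\,b,\qquad\int_Mx^2a,\qquad\int_Mx^3,\qquad\int_Mp_1(M)\,x
\]
vanish for all $b\in H^4(W;\Q)$ and $a\in H^2(W;\Q)$.

The image in $H_4(W)$ of the Poincar\'e dual of $x$ is the difference of the two dual chains, corrected by the track of $h$. It is zero by the choice of $x_1$, so the first number vanishes. Now put $e=2x+a$ in \eqref{eq:sigma}. The terms without $x$ vanish because $M$ bounds over $W$, and $\int_Mxa^2=0$ by what we just proved. We obtain
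\[
0=\frac13\int_M\bigl(p_1(M)\,x-4x^3\bigr)-2\int_Mx^2a\qquad\text{for every }a.
\]
So the second number vanishes, and the fourth is $4$ times the third.

A twist of the homotopy changes the third and fourth numbers by $\pm(1,4)$, and does not change the first two. After finitely many twists all four vanish. By Theorem~\ref{thm:class}, $f_0$ and $f_1$ are isotopic.\qed

\section{$4$--manifolds in $D^7$}\label{sec:D7}

\subsection{Proof of Theorem~\ref{thm:D7}}
We apply Theorem~\ref{thm:emb} to $X=\coprod X_j^\circ$ and $Z=D^7$. The map $L$ extends over $X$, uniquely up to homotopy. The model is $P=D^7\times(\CP^\infty)^k$. After normalizing the meridians, the lift over $C_L$ is $(x_1,\dots,x_k)$. By Lemma~\ref{lem:free}, $\Omega_7(D^7,P)=\calP_k$, and $\theta(\xi)$ is, up to sign, the polynomial of $C_L\cup S(\nu)$.

Use a framing of $L$ to extend $\nu$ to bundles $\nu_j$ over the closed manifolds $X_j$. A formal embedding then amounts to oriented bundles $\nu_j$ of rank $3$, spin structures on $TX_j\oplus\nu_j$, and classes $x_i\in H^2(S(\nu_j))$ of degree $\delta_{ij}$ on the fibers. For $i\neq j$, the class $x_i$ is the pull--back of an arbitrary class $\gamma_{ij}\in H^2(X_j)$. The pair $(\nu_j,x_j)$ has invariants $(c_j,b_j)$ as in Lemma~\ref{lem:bundle}, subject only to $c_j\equiv w_2(X_j)$. By (C2),
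\[
\pm\theta(\xi)=\Phi_{M_L}+\sum_j\Phi_{S(\nu_j)}.
\]
Now substitute the formula of Lemma~\ref{lem:bundle}. The integers $b_j$ contribute an arbitrary element of $I(0)$. So $\theta(\xi)$ can be made zero exactly when the equation of the theorem has a solution.\qed

\subsection{Triangle systems}
A \emph{triangle system} on a finite set $J$ has one integer unknown $y_{ij}=y_{ji}$ for each pair of distinct elements, and one equation
\begin{equation}\label{eq:tri}
q_i^{jl}(y_{ji},y_{li})+q_j^{il}(y_{ij},y_{lj})+q_l^{ij}(y_{il},y_{jl})=0
\end{equation}
for each $3$--element subset $\{i,j,l\}$. Here $q_j^{il}(y,y')=q_j^{li}(y',y)$ is an integer polynomial, possibly zero, of degree at most $1$ in each variable.

\begin{lemma}\label{lem:tri}
The solvability of triangle systems is undecidable.
\end{lemma}
\begin{proof}
The solvability of polynomial equations over $\Z$ is undecidable \cite{Ma}. By introducing new unknowns, we can rewrite any such equation as a system of equations $z_c=F(z_a,z_b)$, where $c\neq a$ and $F$ has degree at most $1$ in each of its two arguments.

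Let $J$ consist of an element $0$, the indices of the unknowns, and two new elements $p,p'$ for each equation. For the equation $z_c=F(z_a,z_b)$, impose
\[
y_{0p}=y_{0a},\quad y_{0p'}=y_{0b},\quad y_{pp'}=F(y_{0p},y_{0p'}),\quad y_{pc}=y_{pp'},\quad y_{0c}=y_{pc}
\]
on the subsets $\{0,a,p\}$, $\{0,b,p'\}$, $\{0,p,p'\}$, $\{p,p',c\}$ and $\{0,p,c\}$, respectively. No subset is used twice. Impose $0=0$ on all other subsets. The result is a triangle system, and it is equivalent to the given system by $z_a=y_{0a}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:undec}}
Let $X_j=\#^{g_j}S^2\times S^2$, and let $H_j=H^2(X_j)$, a sum of $g_j$ hyperbolic planes. Let $\Psi$ be a homogeneous cubic form with integer coefficients, and let $L$ be the link with $\Phi_L=-\Psi$. The subgroup $I(0)$ contains no non--zero homogeneous cubic. By Theorem~\ref{thm:D7} and the last assertion of Lemma~\ref{lem:bundle}, $L$ extends if, and only if,
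\begin{equation}\label{eq:cubic}
\Psi=\frac12\sum_jt_j\,\delta_j^2
\end{equation}
for some linear forms $\delta_j$ in the variables of $\Psi$ with coefficients in $H_j$. We reduce a given triangle system to this problem.

\emph{The lattices.} For $j\in J$, put $g_j=2(|J|-1)$. We choose vectors $a_{ij},b_{ij}\in H_j$, for $i\in J\setminus\{j\}$, which form part of a basis and satisfy
\[
(a_{ij}+y\,b_{ij})\cdot(a_{lj}+y'b_{lj})=
\begin{cases}q_j^{il}(y,y')&\text{if }i\neq l,\\0&\text{if }i=l,\end{cases}
\]
identically in $y$ and $y'$. To do so, write the prescribed Gram matrix, which has zero diagonal, as $U+U^T$ with $U$ integral. Then take the vectors $e_\alpha+\sum_\beta U_{\alpha\beta}e'_\beta$, where $e_\alpha,e'_\alpha$ is a hyperbolic basis.

In the unimodular lattice $H=\bigoplus_{j\in J}H_j$, let $R$ be the span of the vectors $b_{ij}+b_{ji}$, and put $T=R^\perp$. Since the $b_{ij}$ form part of a basis of $H$, the lattice $R$ is a direct summand, and
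\begin{equation}\label{eq:perp}
T^\perp\cap(H_i\oplus H_j)=R\cap(H_i\oplus H_j)=\Z\,(b_{ij}+b_{ji}).
\end{equation}
Each projection $T\to H_j$, written $s\mapsto s_j$, is surjective. Indeed, given $s_j$, we can choose $s_i\in H_i$ for each $i\neq j$ with $s_i\cdot b_{ji}=-s_j\cdot b_{ij}$, and with $s_i\cdot b_{li}=0$ for $l\neq j$.

\emph{The cubic form.} The variables of $\Psi$ are the $t_j$, $j\in J$, and the coordinates of $s\in T$ in a basis of $T$. To the components of $L$ which correspond to these coordinates we assign $g=0$, so the sum in \eqref{eq:cubic} runs over $J$ only. Put
\[
\Psi(t,s)=\sum_{j\in J}t_j\Bigl(\frac{s_j^2}2+\sum_{i\neq j}t_i\,a_{ij}\cdot s_j\Bigr).
\]
All these data are computable from the triangle system. For integers $y_{ij}=y_{ji}$, consider the linear forms
\begin{equation}\label{eq:delta}
\delta_j=s_j+\sum_{i\neq j}t_i(a_{ij}+y_{ij}b_{ij}).
\end{equation}
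Since $s\cdot(b_{ij}+b_{ji})=0$, the difference $\frac12\sum t_j\delta_j^2-\Psi$ is the sum, over all $3$--element subsets, of $t_it_jt_l$ times the left--hand side of \eqref{eq:tri}. So the forms \eqref{eq:delta} solve \eqref{eq:cubic} exactly when the $y_{ij}$ solve the triangle system.

\emph{Every solution has the form \eqref{eq:delta}, up to isometries of the $H_j$.} Let
\[
\delta_j=\phi_j(s)+\sum_{i\in J}t_i\gamma_{ij}
\]
be a solution of \eqref{eq:cubic}. The terms of degree $2$ in $s$ give $\phi_j(s)\cdot\phi_j(s')=s_j\cdot s'_j$. The composite of $\phi_j$ with a section of $T\to H_j$ is then an isometry of the unimodular lattice $H_j$ into itself, so it is bijective. If $s_j=0$, then $\phi_j(s)$ is orthogonal to all of $H_j$, and so it vanishes. After applying an isometry of $H_j$, we may therefore assume that $\phi_j(s)=s_j$.

Now compare the terms of degree $1$ in $s$. The coefficient of $t_j^2$ gives $\gamma_{jj}\cdot s_j=0$ for all $s\in T$, so $\gamma_{jj}=0$. The coefficient of $t_it_j$ shows that $(\gamma_{ij}-a_{ij})+(\gamma_{ji}-a_{ji})$ lies in $T^\perp$. By \eqref{eq:perp}, it equals $y_{ij}(b_{ij}+b_{ji})$ for some integer $y_{ij}$. This is \eqref{eq:delta}.

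Thus $L$ extends if, and only if, the triangle system is solvable. The theorem follows from Lemma~\ref{lem:tri}.\qed

\begin{thebibliography}{99}
\bibitem{Av} S. Avvakumov, \emph{The classification of linked $3$--manifolds in $6$--space}, Algebr. Geom. Topol. 22 (2022).
\bibitem{BH} J. Bo\'echat, A. Haefliger, \emph{Plongements diff\'erentiables des vari\'et\'es orient\'ees de dimension $4$ dans $\mathbb R^7$}, in: Essays on Topology and Related Topics, Springer (1970), 156--166.
\bibitem{Br} W. Browder, \emph{Embedding smooth manifolds}, Proc. Internat. Congr. Math. (Moscow, 1966), 712--719.
\bibitem{CKMVW} M. \v{C}adek, M. Kr\v{c}\'al, J. Matou\v{s}ek, L. Vok\v{r}\'inek, U. Wagner, \emph{Extendability of continuous maps is undecidable}, Discrete Comput. Geom. 51 (2014), 24--66.
\bibitem{CS} D. Crowley, A. Skopenkov, \emph{A classification of smooth embeddings of $4$--manifolds in $7$--space, II}, Internat. J. Math. 22 (2011), 731--757.
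\bibitem{Dax} J.-P. Dax, \emph{\'Etude homotopique des espaces de plongements}, Ann. Sci. \'Ecole Norm. Sup. 5 (1972), 303--377.
\bibitem{GK} T. Goodwillie, J. Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. 8 (2015), 651--674.
\bibitem{GW} T. Goodwillie, M. Weiss, \emph{Embeddings from the point of view of immersion theory, II}, Geom. Topol. 3 (1999), 103--118.
\bibitem{H1} A. Haefliger, \emph{Knotted $(4k-1)$--spheres in $6k$--space}, Ann. of Math. 75 (1962), 452--466.
\bibitem{H2} A. Haefliger, \emph{Differentiable links}, Topology 1 (1962), 241--244.
\bibitem{H3} A. Haefliger, \emph{Differentiable embeddings of $S^n$ in $S^{n+q}$ for $q>2$}, Ann. of Math. 83 (1966), 402--436.
\bibitem{Hu} J.\,F.\,P. Hudson, \emph{Concordance, isotopy, and diffeotopy}, Ann. of Math. 91 (1970), 425--448.
\bibitem{KW} J. Klein, B. Williams, \emph{Homotopical intersection theory, I}, Geom. Topol. 11 (2007), 939--977.
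\bibitem{Kr} M. Kreck, \emph{Surgery and duality}, Ann. of Math. 149 (1999), 707--754.
\bibitem{Le} J. Levine, \emph{A classification of differentiable knots}, Ann. of Math. 82 (1965), 15--50.
\bibitem{MW} F. Manin, S. Weinberger, \emph{Algorithmic aspects of immersibility and embeddability}, arXiv:1812.09413.
\bibitem{Ma} Yu. Matiyasevich, \emph{Hilbert's tenth problem}, MIT Press (1993).
\bibitem{Mo} T. Moriyama, \emph{An invariant of embeddings of $3$--manifolds in $6$--manifolds and Milnor's triple linking number}, arXiv:0806.3733.
\bibitem{Sk} A. Skopenkov, \emph{A classification of smooth embeddings of $3$--manifolds in $6$--space}, Math. Z. 260 (2008), 647--672.
\bibitem{Ta} M. Takase, \emph{Homology $3$--spheres in codimension three}, Internat. J. Math. 17 (2006), 869--885.
\bibitem{Te} P. Teichner, \emph{On the signature of four--manifolds with universal covering spin}, Math. Ann. 295 (1993), 745--759.
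\bibitem{W1} C.\,T.\,C. Wall, \emph{Classification problems in differential topology, V}, Invent. Math. 1 (1966), 355--374.
\bibitem{W2} C.\,T.\,C. Wall, \emph{Geometrical connectivity, I}, J. London Math. Soc. 3 (1971), 597--604.
\bibitem{W3} C.\,T.\,C. Wall, \emph{Surgery on compact manifolds}, second edition, Amer. Math. Soc. (1999).
\end{thebibliography}

\end{document}
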